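# Free energies of sparse random graphs converge without concavity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Salez proved that additive, Lipschitz, concave graph parameters have an infinite-volume limit on random graphs with prescribed degrees. We remove both concavity and additivity for all parameters defined by summing or optimizing over local statistics of colourings. In particular, every finite spin system with positive weights has a limiting free energy, the minimum bisection ratio converges, and random regular graphs converge in the local-global sense. We also show that additivity and the Lipschitz property alone do not imply convergence, which answers Salez's question.

## 1. Introduction

Graphs may have loops and multiple edges. Let $\mathbb G_n$ be the configuration model with degree sequence $d_n$. We assume that the empirical law of $d_n$ tends to a law $\mu$ and that its mean tends to the mean $\bar\mu<\infty$ of $\mu$. A graph parameter is *$\kappa$-Lipschitz* if adding an edge changes it by at most $\kappa$.

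### Previous results

Building on Bayati, Gamarnik and Tetali [7] and Gamarnik [15], Salez [21] proved that $f(\mathbb G_n)/n$ converges whenever $f$ is additive, Lipschitz and *concave*. Concavity means that the matrix of edge increments is conditionally negative semidefinite. Huang [17] extended the method to maximum bisection. Aronow and Lopatto [3] recently showed that maximum bisection and maximum cut have the same limit on regular graphs. Coja-Oghlan and Perkins [12] obtained variational formulas under a positivity condition of the same kind.

Outside this setting, limits were known for particular models, such as the ferromagnetic Ising model [13], and under a second-moment condition [4]. For minimum bisection there were large-degree asymptotics [14] and bounds at fixed degree, such as $0.103295n$ and $0.139822n$ for cubic graphs [19]. Convexity was removed in 2026 for Gaussian mean-field spin glasses (see [10] and its references), but those results do not cover sparse graphs.

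Right-convergence of sparse random graphs [15] and local-global convergence of random regular graphs [16] have, to my knowledge, remained open. So has the stronger conjecture of Backhausz, Bordenave and Szegedy [4] that upper and lower sofic entropies agree.

### New results

Fix a degree bound $D$, a finite spin set $A$ and a radius $r_0$. For a graph $G=(V,E)$ of maximum degree at most $D$ and $\sigma\in A^V$, let $\Lambda(G,\sigma)$ be the empirical law of the isomorphism types of rooted, spin-labelled $r_0$-balls. It lies in a fixed finite-dimensional simplex. For a continuous function $\Phi$ on this simplex, put
$$F_\Phi(G)=\log\sum_{\sigma\in A^V}e^{|V|\Phi(\Lambda(G,\sigma))}.$$

**Theorem 1.** *If all degrees are at most $D$, then $F_\Phi(\mathbb G_n)/n$ converges, almost surely and in mean, to a constant depending only on $\Phi$ and $\mu$.*

Call $f$ *locally approximable* if, for all $D$ and $\varepsilon>0$, there are $A,r_0,\Phi$ and $b\in\mathbb R$ such that $|f(G)-bF_\Phi(G)|\le\varepsilon|V|$ for all sufficiently large graphs of maximum degree at most $D$.

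**Theorem 2.** *Let $f$ be $\kappa$-Lipschitz and locally approximable. For every $\mu$ with finite mean, $f(\mathbb G_n)/n$ converges almost surely to a constant $\Psi(\mu)$. The function $\Psi$ is $2\kappa$-Lipschitz for the Wasserstein distance $\mathcal W$.*

**Corollary 3.**

*(a) Theorem 2 applies to $\log\sum_\sigma\prod_v u(\sigma_v)\prod_{vw\in E}J(\sigma_v,\sigma_w)$ for every positive $u$ and every positive symmetric $J$. It also applies to minimum bisection.*

*(b) For bounded degrees, each of the sets $\{\Lambda(\mathbb G_n,\sigma):\sigma\in A^n\}$ converges almost surely, in Hausdorff distance, to a deterministic set. That is, $\mathbb G_n$ converges locally-globally.*

*(c) For bounded degrees, let $\mathcal N_n(\varepsilon)$ count the $\sigma$ with $\|\Lambda(\mathbb G_n,\sigma)-\Lambda_0\|\le\varepsilon$. For every $\Lambda_0$, almost surely,*
$$\lim_{\varepsilon\downarrow0}\liminf_n\tfrac1n\log\mathcal N_n(\varepsilon)=\lim_{\varepsilon\downarrow0}\limsup_n\tfrac1n\log\mathcal N_n(\varepsilon),$$
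*and this value is deterministic.*

*All three statements hold for uniform simple $d$-regular graphs. The convergence in (a) also holds for $G(n,c/n)$.*

Part (b) proves the conjecture in [16], and part (c) the conjecture in [4]. Theorem 2 covers all the examples listed in [21]. We do not claim that every abstract concave parameter is locally approximable, nor that $\Psi$ is concave.

Salez asked whether every additive Lipschitz parameter converges. It does not, so some further hypothesis is needed.

**Theorem 4.** *There is an additive $1$-Lipschitz parameter $f$ such that $f(\mathbb G_n)/n$ does not converge in distribution on the cubic configuration model.*

### Method

Take a Gibbs sample along a subsequence attaining the limsup of the free energy. We rewire a small fraction of the edges, without losing entropy, so that its local limit becomes a finite-state Markov tree (Section 3). This tree defines a planted model of *every* size.

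The planted graph must be close to uniform in relative entropy. Otherwise a cavity computation produces a stable belief-propagation fixed point (Section 5). That fixed point can be evaluated locally on the original subsequence, where it violates a counting inequality (Section 6).

We borrow Markov approximations and entropy counting from [5, 8, 9], the cavity scheme from [1, 11, 12], pinning from [11, 20], and the notion of endogeny from [2].

## 2. Preliminaries

A vertex $v$ of degree $d$ has half-edges $(v,1),\dots,(v,d)$, whose second coordinates are their *ports*. We view a graph as a degree sequence together with a matching of half-edges. The partner of $h$ is $h^*$, and unmatched half-edges are *free*. We write $H$ for entropy, $H_2$ for binary entropy and $\|\cdot\|$ for total variation distance.

We use three standard facts.

**(F1)** Let $f$ be $\kappa$-Lipschitz and let $G$ be a uniform maximal matching of $M$ half-edges. Azuma's inequality gives $\log \mathbb Ee^{t(f(G)-\mathbb Ef(G))}\le C\kappa^2t^2M$. Hence $f(G)$ is exponentially concentrated. By the variational formula for relative entropy, any random maximal matching $G'$ satisfies
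$$|\mathbb Ef(G')-\mathbb Ef(G)|\le C\kappa\sqrt{M\,\mathrm{KL}(G'\|G)}.$$

**(F2)** For two degree sequences of length $n$, the configuration-model expectations of $f/n$ differ by at most $2\kappa$ times the Wasserstein distance between the empirical degree laws. This is [21, Proposition 2]. Its proof uses only isomorphism invariance and the Lipschitz property, and it respects a degree bound.

**(F3)** Suppose the laws of $(X,Y)$ and $(X',Y')$ are within $\varepsilon\le1/2$, and $X,X'$ take at most $M$ values. Then $|H(X|Y)-H(X'|Y')|\le2\varepsilon\log M+2H_2(\varepsilon)$. Moreover, the two conditional laws are within $2\varepsilon$ on average.

The letter $N$ denotes a size tending to infinity along a subsequence. It comes with a deterministic degree sequence that is bounded by $D$, has even sum, and has limiting law $\mu$ with $\bar\mu>0$. Let $\mathcal M_N$ be the set of perfect matchings. For random $G\in\mathcal M_N$, put
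$$\Delta(G)=\log|\mathcal M_N|-H(G).$$
This is the relative entropy of $G$ with respect to the uniform law.

Random labelled graphs *converge locally* to a random rooted labelled tree if, for each radius, the empirical law of balls (with labels and ports) converges in probability to the law of the tree's ball. The *half-tree* $T_h$ is the component containing $h$ after its edge is cut, rooted at $h$. A local limit determines the limit law of $(T_h,T_{h^*})$ for a uniform half-edge $h$.

### A counting inequality

**Lemma 5** (cf. [5, 8, 9]). *Let $G\in\mathcal M_N$ carry random labels from fixed finite sets: vertex labels $a_v$ that determine the degree, and half-edge labels $y_h$ satisfying $y_{h^*}=\bar y_h$ for a fixed involution. Suppose the empirical laws of $(a_v,(y_h)_{h\in v})$ and of $y_h$ converge in probability to the laws of $W$ and $Y$. Then*
$$H(a,y\mid G)-\Delta(G)\le N\Big[H(W)-H(\mu)-\frac{\bar\mu}2H(Y)\Big]+o(N).$$

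*Proof.* The left side equals $H(G,a,y)-\log|\mathcal M_N|$. Conditioning on the empirical laws $W_N,Y_N$ costs $O(\log N)$. If $\mu_N$ is the empirical degree law, there are then at most $e^{N(H(W_N)-H(\mu_N))}$ labellings.

Suppose $M_y$ of the $M$ half-edges have label $y$. At most $\prod_y\sqrt{M_y!}$ matchings are compatible with a given labelling, whereas $|\mathcal M_N|\ge\sqrt{M!/M}$. The ratio is at most $e^{-MH(Y_N)/2+O(\log N)}$. Bound the conditional entropy by the logarithm of the number of possibilities and take expectations. ∎

### Markov trees

Let $\mathcal S$ be a finite set of *states*. Each state $s$ has a degree $d(s)\le D$ and port *colours* $c_1(s),\dots,c_{d(s)}(s)$ in a finite set $\mathcal C$. An assignment of states gives the half-edge $h=(v,i)$ the colour $x_h=c_i(s_v)$.

Let $p$ be a law on $\mathcal S$ with degree law $\mu$, and put
$$\pi(c)=\bar\mu^{-1}\sum_s p(s)\,\#\{i:c_i(s)=c\}.$$
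States and colours of probability zero are omitted from limit objects. A *kernel* is a symmetric function $\psi\ge0$ on $\mathcal C^2$ with $\sum_{c'}\psi(c,c')\pi(c')=1$ for all $c$.

In the *Markov tree* $\mathbb T(p,\psi)$, the root state has law $p$. Independently, each unused half-edge of colour $c$ is joined to port $i$ of a new vertex of state $s$ with probability $\psi(c,c_i(s))p(s)/\bar\mu$. The *Markov half-tree* starts from a state and root port $(s,i)$, chosen with probability $p(s)/\bar\mu$, and grows in the same way through the other ports. Across an edge of $\mathbb T(p,\psi)$, the pair $(T_h,T_{h^*})$ has density $\psi(x_h,x_{h^*})$ with respect to two independent Markov half-trees.

If $c\mapsto\bar c$ is an involution preserving $\pi$, set
$$\psi_0(c,c')=\mathbf 1_{c'=\bar c}/\pi(c).$$
A matching is *proper* if $x_{h^*}=\bar x_h$ on every edge.

## 3. Rewiring to a Markov limit

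**Proposition 6.** *Let $(G,s)$ be proper, with $G\in\mathcal M_N$, and suppose it converges locally to a tree with root-state law $p$. Let $P$ be the limit law of $(T_h,T_{h^*})$ and $P_1$ its marginal. Assume*
$$\|P-\psi_0\cdot(P_1\otimes P_1)\|\le\delta,\tag{1}$$
*where $\psi_0$ is evaluated at the two root colours. Then there are proper $G'\in\mathcal M_N$, with the same states, such that:*

1. *$(G',s)$ converges locally to $\mathbb T(p,\psi_0)$;*
2. *$\mathbb E|G\triangle G'|\le\delta\bar\mu N+o(N)$;*
3. *$H(G',s)\ge H(G,s)-o(N)$.*

We call the left side of (1) the *defect*. It measures the failure of conditional independence of the two half-trees given $x_h$.

*Proof.* Fix $K$. Give each edge an independent uniform *class* in $\{1,\dots,K\}$, and record it on both half-edges. The edges of each class have defect at most $\delta$. We rematch the classes in increasing order.

*Stage $j$.* The *view* of a class-$j$ half-edge is the rooted labelled subgraph reachable from its vertex along at most $K$ edges of classes below $j$. Views do not depend on the matching of class $j$.

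The *table* $t(\tau,\tau')$ of that matching counts half-edges with view $\tau$ whose partner has view $\tau'$. Among tables of proper matchings of the class-$j$ half-edges, let $t'$ be one realized by the largest number of matchings. Wherever $t>t'$, cut a uniformly chosen set of edges to remove the excess. Then rematch the freed half-edges uniformly, subject to having table $(t'-t)_+$.

Let $P^{(j)}$ be the limit of the normalized table $t$. By Stirling's formula, $t'$ asymptotically maximizes entropy among proper tables with the given marginals. Thus its normalization converges to the unique maximizer
$$Q^{(j)}=\psi_0\cdot(P^{(j)}_1\otimes P^{(j)}_1).$$
Integrality causes no difficulty: round a slightly reduced target table down, and match the remaining $o(N)$ half-edges, whose colours are still balanced.

*Local limit after a stage.* Explore the new graph from a uniform root. Asymptotically, class-$j$ edges with views $(\tau,\tau')$ are cut independently with probability $(1-Q^{(j)}/P^{(j)})_+(\tau,\tau')$. A freed half-edge with view $\tau$ receives a partner of view $\tau'$ with probability proportional to $(Q^{(j)}-P^{(j)})_+(\tau,\tau')$. This partner is uniform among the freed half-edges with that view.

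With probability tending to one, a bounded exploration samples only from groups of linear size, and its different pieces do not meet. The same holds for two independent roots. So the new graph again converges locally to a tree with a deterministic law.

Now take a root edge of class $i>j$. No view used at stage $j$ crosses it. The exploration therefore transforms its two half-trees by independent applications of one Markov kernel, which preserves root colours. Such a transformation maps $\psi_0\cdot(P_1\otimes P_1)$ to the corresponding measure for the new marginal, and it contracts total variation. Hence the defect of class $i$ stays at most $\delta$.

By induction, $\|P^{(j)}-Q^{(j)}\|\le\delta$ at every stage. Stage $j$ thus contributes at most $\delta\bar\mu N/K+o(N)$ to $\mathbb E|G\triangle G'|$. This proves 2.

*Entropy.* Condition on the states, the half-edge classes, the matchings of the other classes, and $t$. Conditioning on $t$ costs $O(\log N)$. View-preserving permutations of the class-$j$ half-edges act transitively on the matchings with a given table, and our operation commutes with them. It therefore maps the uniform law for table $t$ to the uniform law for table $t'$.

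Relative entropy with respect to these uniform laws cannot increase, and $t'$ has at least as many matchings as $t$. So each stage loses at most $O(\log N)$ entropy. Introducing the classes added exactly $|G|\log K$, and forgetting them at the end loses at most that much. This proves 3.

*The final limit.* Let $\Gamma$ be a finite proper tree with states, ports and half-edge classes, whose edges have distinct classes. We claim that its number of label-preserving embeddings, divided by $N$, tends to
$$\prod_{v\in\Gamma}p(s_v)K^{-d(s_v)}\prod_{hh^*\in\Gamma}\frac{K}{\bar\mu\,\pi(x_h)}.\tag{2}$$
This is clear for a single vertex. Otherwise remove the edge of highest class $j$, and let $c$ be the colour of one of its halves. The presence of each remaining piece is determined by the corresponding stage-$j$ view. Classes up to $j$ never change after stage $j$, so the two views have limit law $Q^{(j)}$. The density of $\Gamma$ is therefore the product of the densities of the two pieces, times $K/(\bar\mu\pi(c))$. This proves (2) by induction.

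Formula (2) also holds for $\mathbb T(p,\psi_0)$ with independent edge classes. In that tree, a ball of radius $R$ has distinct edge classes with probability $1-O_R(1/K)$. So the limit law of $R$-balls in $G'$ is within $O_R(1/K)$ of the Markov law. Letting $K\to\infty$ slowly with $N$ gives all three conclusions. ∎

## 4. The planted model and the transfer theorem

Throughout Sections 4–6, fix $p$, a **strictly positive** kernel $\psi$, and $\gamma\in(0,1)$. Put
$$\alpha=\frac{(1-\gamma)\bar\mu}2,\qquad \nu(c,c')=\pi(c)\pi(c')\psi(c,c'),\qquad I_\psi=\sum_{c,c'}\nu(c,c')\log\psi(c,c').$$

The *planted model* $\mathbb P_{n,\lambda}$ has $n$ independent states of law $p$. A Poisson($\lambda$) number of edges are inserted successively. Each edge draws $(c,c')\sim\nu$ and joins uniformly chosen distinct free half-edges of these colours. If this ever becomes impossible, the matching is declared empty. We always take $\lambda=\alpha n+O(1)$. Then failure is exponentially unlikely, and about a fraction $\gamma$ of the half-edges stay free.

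Let $M_c$ and $M_c^\circ$ count all half-edges and free half-edges of colour $c$. For nonempty $G$,
$$\mathbb P_{n,\lambda}(s,G)=e^{-\lambda}\prod_vp(s_v)\prod_{hh^*\in G}2\lambda\nu(x_h,x_{h^*})\prod_c\frac{M_c^\circ!}{M_c!}.\tag{3}$$

Call a configuration *good* if the numbers of vertices of each state, and of edges of each colour pair, are within $O(n^{2/3})$ of their means. The complement has probability $e^{-\Omega(n^{1/3})}$, so it is negligible in all entropy computations below.

Let $\mathcal K_n$ be the relative entropy of $G\sim\mathbb P_{n,\alpha n}$ with respect to a uniform partial matching, conditionally on the degrees and the number of edges. On good configurations, (3) and Stirling's formula show that the log-likelihood ratio *given $s$* is $\alpha nI_\psi+o(n)$. Subtracting the mutual information of $s$ and $G$ given the degrees yields
$$\mathcal K_n=H(s\mid G)-n\,[H(p)-H(\mu)-\alpha I_\psi]+o(n).\tag{4}$$

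**Theorem 7 (transfer).** *Suppose that, along some subsequence, $(G_N,s)$ converges locally to $\mathbb T(p,\psi)$, with $G_N\in\mathcal M_N$. Then*
$$\limsup_{n\to\infty}\frac{\mathcal K_n}n\le\liminf_N\frac{\Delta(G_N)}N,$$
*where $n$ runs over all integers.*

### Fixed points

For $\theta\in[0,1]$, the *observation* $a_v$ reveals the degree of $v$ and, independently with probability $\theta$, its state. A *message* is a probability vector $m$ on $\mathcal C$. Write $(\psi m)(c)=\sum_{c'}\psi(c,c')m(c')$.

Let $\zeta$ be a law on messages with mean $\pi$. For $k\ge1$, the *depth-$k$ experiment* is as follows.

Take a Markov half-tree with root half-edge $o$. Erase each edge independently with probability $\gamma$, discarding everything beyond it. The half-edge pointing towards the root from a vertex of depth $j$ has *level* $j$, and $o$ has level $0$. An observer sees the tree at depths below $k$, with its ports, erasures and observations. For each level-$k$ half-edge $g$, the observer also sees a message $m_g$, drawn independently from $m(x_g)\zeta(dm)/\pi(x_g)$.

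The posterior law of the states at depths below $k$ is proportional to
$$\prod_vp(s_v\mid a_v)\prod_{\text{internal }hh^*}\psi(x_h,x_{h^*})\prod_{g\text{ of level }k}(\psi m_g)(x_{g^*}).\tag{5}$$
Let $m_o$ be the posterior law of $x_o$. It can be computed recursively from level $k$ towards the root by the depth-one rule, which is belief propagation.

Call $\zeta$ a *fixed point* at $\theta$ if $m_o\sim\zeta$ when $k=1$. By Bayes' rule, $(x_o,m_o)$ then has law $m(c)\zeta(dm)$. Call a fixed point *stable* if
$$\chi_k(\theta,\zeta):=\mathbb E\sum_{g\text{ of level }k}|\mathrm{Cov}(x_o,x_{g^*})|^2\xrightarrow[k\to\infty]{}0.$$
Here $\mathrm{Cov}$ is the posterior covariance matrix of the two colour-indicator vectors, and $|\cdot|$ is the Frobenius norm.

Finally, define the Bethe functional
$$B(\theta,\zeta)=\mathbb E[Z\log Z]-\alpha\,\mathbb E[Z'\log Z'],$$
where
$$Z=\sum_sp(s\mid a)\prod_{i\le d(s)}(\psi m_i)(c_i(s)),\qquad Z'=m\cdot\psi m'.$$
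In these expectations all variables are independent: $a$ is the observation of a $p$-distributed state, $m_i\sim\gamma\delta_\pi+(1-\gamma)\zeta$, and $m,m'\sim\zeta$.

Since $\psi>0$, both $B$ and $\chi_k$ are finite sums of integrals of continuous functions against powers of $\zeta$. They are therefore continuous in $(\theta,\zeta)$. The same integrals define them when the mean of $\zeta$ is not exactly $\pi$.

**Proposition 8.** *For each $\theta_0\in(0,1)$ there are $\theta\le\theta_0$ and a stable fixed point $\zeta$ at $\theta$ with $\limsup_n\mathcal K_n/n\le B(\theta,\zeta)$.*

**Proposition 9.** *Under the hypothesis of Theorem 7, every stable fixed point satisfies*
$$B(\theta,\zeta)\le\liminf_N\Delta(G_N)/N+H_2(\theta)+\theta\log|\mathcal S|.$$

Theorem 7 follows from these two propositions by letting $\theta_0\to0$.

## 5. Proof of Proposition 8

Draw $\theta$ uniformly from $[0,\theta_0]$, and observe $O=(\theta,a,G)$ in the planted model. Put $S(n,\lambda)=H(s\mid O)$. Write $\langle\cdot\rangle$ for posterior expectation and $m_h$ for the posterior law of $x_h$. Let $\zeta_n$ be the empirical law of $m_h$ over the free half-edges. Constants in this section may depend on $p,\psi,\gamma,\theta_0$.

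### Step 1: correlations

For fixed $\theta$, let $\varphi(\theta)=H(s\mid G,a)$. Differentiating in the revealing probability gives
$$\varphi'=-\sum_vH(s_v\mid G,a_{-v}),\qquad \varphi''=\sum_{u\ne v}I(s_u;s_v\mid G,a_{-u,-v}),$$
where the subscripts indicate omitted observations. We have $-n\log|\mathcal S|\le\varphi'\le0$. Also, $I(s_u;s_v\mid G,a)$ equals $(1-\theta)^2$ times the corresponding term of $\varphi''$. Integrating over $\theta$ and applying Pinsker's inequality gives
$$\mathbb E\sum_{h,g}|\mathrm{Cov}(x_h,x_g)|^2\le Cn.\tag{6}$$

It follows, as in [6], that for fixed $b$ and independent uniform free half-edges $h_1,\dots,h_b$,
$$\mathbb E\big\|\mathrm{Law}(x_{h_1},\dots,x_{h_b}\mid O)-m_{h_1}\otimes\dots\otimes m_{h_b}\big\|\to0.\tag{7}$$
To see this, fix colours $c_i$ and set $f_{i,h}(x)=\mathbf 1_{x_h=c_i}-m_h(c_i)$. For two independent posterior samples $x,x'$, let $R_i$ be the average of $f_{i,h}(x)f_{i,h}(x')$ over free $h$. The average of $\langle\prod_if_{i,h_i}\rangle^2$ over the $h_i$ is $\langle\prod_iR_i\rangle\le\langle R_1^2\rangle^{1/2}$. This tends to zero in mean by (6). Expanding each indicator into its mean and its centred part proves (7).

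### Step 2: removing a bounded piece

Let $\Gamma$ be a set of $j=O(1)$ vertices in a good configuration, and let $(s^-,O^-)$ be what remains after deleting them. The remainder has $M^\circ=\gamma\bar\mu n+O(n^{2/3})$ free half-edges. For $\lambda,\lambda'=\alpha n+O(1)$, formula (3) gives, conditionally on $\theta$,
$$\frac{\mathbb P_{n,\lambda}(s,O)}{\mathbb P_{n-j,\lambda'}(s^-,O^-)}=(1+O(n^{-1/3}))\,\gamma^{\#\text{free in }\Gamma}\prod_{v\in\Gamma}p(s_v,a_v)\prod_{e\text{ inside }\Gamma}\frac{(1-\gamma)\psi_e}{\bar\mu n}\prod_{e\text{ leaving }\Gamma}\frac{(1-\gamma)\psi_e}{M^\circ}.\tag{8}$$
Here $\psi_e$ is $\psi$ evaluated at the colours of $e$. Indeed, up to the stated error, the factorials contribute:

- $1/(\bar\mu n\pi(c))$ for each half-edge of $\Gamma$ of colour $c$;
- $\gamma\bar\mu n\pi(c)$ for each free half-edge of $\Gamma$ of colour $c$;
- $1/(\gamma\bar\mu n\pi(c))$ for each outside partner of colour $c$.

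Changing $\lambda$ by $O(1)$ multiplies (3) by $1+O(n^{-1/3})$. By (F3), such a change has no asymptotic effect on the law of $(\theta,\zeta_n)$.

Choose a uniform free half-edge $o$, and let $\Gamma$ consist of the vertices at distance below $k$ from its vertex. For each tree shape, sum (8) over the $(1+o(1))n^j$ choices of vertex names. Multiply by the probability $(1+o(1))/(\gamma\bar\mu n)$ of choosing $o$. The result is the weight of that shape in the erased Markov half-tree. Its boundary is attached to uniform free half-edges of a sample from $\mathbb P_{n-j,\lambda'}$, with a factor $\psi_e$ for each attachment.

These weights have total mass $1-o(1)$, because the average of $\psi(c,x_h)$ over free $h$ is $1+O(n^{-1/3})$. So they describe the true law up to $o(1)$ in total variation.

All attachment factors are bounded above and below. Thus (F3) and (7) have two consequences.

**(i)** The posterior on $\Gamma$ is asymptotically (5), with boundary messages taken from the remainder. The shape and these messages are asymptotically distributed as in the depth-$k$ experiment for the empirical message law $\zeta^-$ of the remainder.

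**(ii)** The weak distance between $\zeta_n$ and $\zeta^-$ tends to zero in probability. Indeed, (7) with one additional uniform free half-edge shows that the attachments change its posterior by $o(1)$.

Consider a subsequence along which $(\theta,\zeta_n)$ converges in law to $(\theta,\zeta)$. By (ii) with $k=1$, iterated, the models of size $n-j$ have the same limit for each fixed $j$. The mean of $\zeta$ is $\pi$, since the empirical law of the free colours concentrates at $\pi$.

Let $\zeta'$ be the output law of the depth-one experiment for $(\theta,\zeta)$, and let $u,w$ be continuous functions. Since $o$ is uniform,
$$\mathbb E[u(\theta,\zeta_n)w(m_o)]\to\mathbb E\Big[u(\theta,\zeta)\int w\,d\zeta\Big].$$
By (i) and (ii), the same quantity tends to $\mathbb E[u(\theta,\zeta)\int w\,d\zeta']$. Hence $\zeta'=\zeta$ almost surely.

Likewise, (i) and (6) give $\sum_{k\le K}\mathbb E\chi_k(\theta,\zeta)\le C$ for every $K$, with $C$ independent of $K$. Therefore **every such limit $\zeta$ is almost surely a stable fixed point.**

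### Step 3: the graph left by deleting a vertex

Delete the last vertex $v$ from $\mathbb P_{n+1,\alpha(n+1)}$. We claim that
$$H(s^-\mid O^-)=S(n,\alpha n-\alpha)+o(1).\tag{9}$$
In both models, the states and observations have the same law. Given these and the vector of edge counts by unordered colour pair, both matchings are uniform.

Apart from the negligible failure event, the count vector in the larger model is $X+Y$. Here $X$ is the Poisson count vector of $\mathbb P_{n,\alpha n-\alpha}$, and $Y$ is an independent Poisson count vector of total mean $2\alpha$. Both are independent of the states.

Given good counts, a half-edge of $v$ of colour $c$ is matched to colour $c'$ with probability $(1-\gamma)\nu(c,c')/\pi(c)$, independently over ports, up to a total error $O(n^{-1/3})$. So the vector of deleted edges agrees, with probability $1-O(n^{-1/3})$, with a bounded vector $Y'$ that is independent of $(s^-,a^-,X,Y)$ and satisfies $\mathbb EY'=\mathbb EY$.

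Let $u$ be $1$-Lipschitz for the $\ell^1$ distance. Every coordinate of $X$ has mean of order $n$, so a unit shift changes the law of $X$ by $O(n^{-1/2})$. Hence $z\mapsto\mathbb Eu(X+z)$ has second differences $O(n^{-1/2})$. Since $Y-Y'$ is centred with bounded second moment,
$$\mathbb Eu(X+Y-Y')-\mathbb Eu(X)=O(n^{-1/2}).$$

By Kantorovich duality, the two count vectors can be coupled at expected distance $O(n^{-1/3})$, keeping the states and observations equal. Sample a uniform matching with the coordinatewise minimum of the counts, and extend it randomly in the two ways. The resulting graphs differ in $O(n^{-1/3})$ edges on average.

Their symmetric difference is a subset of a set of size $O(n^2)$, so its entropy is $O(n^{-1/3}\log n)$. Thus both $H(s,G\mid a,\theta)$ and $H(G\mid a,\theta)$ agree in the two models up to $o(1)$. This proves (9).

### Step 4: entropy increments

Work along a subsequence as in Step 2. Let $R$ record which half-edges of $v$ are free and the partners of the others. The chain rule gives
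$$H(s\mid O)-H(s^-\mid O^-)=H(s_v,a_v,R\mid s^-,O^-)-H(a_v,R\mid O^-).$$

By (8), the joint law is within $O(n^{-1/3})$ of the following one. The remainder has law $\mathbb P_{n,\alpha n-\alpha}$, and $s_v\sim p$ is independent of it. Each half-edge of $v$ stays free with probability $\gamma$, and otherwise picks a free partner with probability proportional to $\psi$. The normalizing constant is $M^\circ(1+O(n^{-1/3}))$.

The variable $R$ takes polynomially many values, so (F3) allows us to compute with this law. The factors $\gamma$, $1-\gamma$ and $M^\circ$ cancel between the two entropies. The factors $\psi$ contribute $-2\alpha I_\psi+o(1)$ to the first entropy. Their posterior average is $Z+o(1)$ by (7), and this average is also the density of the observed attachments relative to uniform ones. Together with (9), this gives
$$S(n+1,\alpha(n+1))-S(n,\alpha n-\alpha)=H(s_v\mid a_v,\theta)-2\alpha I_\psi+\mathbb E[Z\log Z]+o(1).$$

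Next we add edges. The order and orientations of the edges carry no information about $s$ given $G$. So, up to a negligible error, $\partial_\lambda S(n,\lambda)=-I(s;e\mid O)$, where $e$ is the next oriented edge. On good configurations, $e=(h,h')$ has conditional probability $(1+O(n^{-1/3}))\psi(x_h,x_{h'})/(M^\circ)^2$. By (F3) and (7),
$$S(n,\alpha n-\alpha)-S(n,\alpha n)=\alpha\big(I_\psi-\mathbb E[Z'\log Z']\big)+o(1).$$

Choose the subsequence to attain the limsup of $S(n+1,\alpha(n+1))-S(n,\alpha n)$. Adding the last two displays yields
$$\limsup_n S(n,\alpha n)/n\le H(s_v\mid a_v,\theta)-\alpha I_\psi+\mathbb EB(\theta,\zeta).$$

The observations are conditionally independent given the states and $\theta$. Therefore
$$H(s\mid G)\le S(n,\alpha n)+n\,[H(p)-H(\mu)-H(s_v\mid a_v,\theta)].$$
By (4), $\limsup\mathcal K_n/n\le\mathbb EB(\theta,\zeta)$. Some realization of $(\theta,\zeta)$ is a stable fixed point whose value is at least this mean. ∎

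## 6. Proof of Proposition 9

### Step 1: the messages are functions of the tree

Since $\zeta$ is a fixed point, the depth-$k$ experiments are consistent. Kolmogorov's theorem gives a half-tree with messages at all levels that satisfy the belief-propagation recursion.

Let $\mathcal F_k$ contain the states, ports, observations and erasures at depths below $k$, together with the level-$k$ colours. Given $\mathcal F_k$, the level-$k$ messages are independent.

Resampling one message $m_g$ multiplies (5) by a function $q(x_{g^*})$. This function is bounded above and below by positive constants depending only on $\psi$. The resulting change in $m_o(c)$ is $\mathrm{Cov}(\mathbf 1_{x_o=c},q)/\langle q\rangle$. The Efron–Stein inequality therefore gives
$$\mathbb E\,|m_o-\mathbb E[m_o\mid\mathcal F_k]|^2\le C\chi_k\to0.$$

So $m_o$ is a measurable function $\mathfrak m$ of the half-tree with its states, observations and erasures. Every sub-half-tree, with its messages, has a law absolutely continuous with respect to that of the whole. Hence all messages are given by the same function.

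Now add independent observations and erasure marks to $\mathbb T(p,\psi)$, and put $m_h=\mathfrak m(T_h)$ for every half-edge $h$.

### Step 2: a finite labelling

Fix integers $k,L\ge1$ and a real $\eta>0$. Let the $\xi_h$ be independent and uniform on $\{-L,\dots,L\}^{\mathcal C}$. Set
$$w_h=\lfloor m_h/\eta\rfloor+\xi_h,\qquad \ell=H(\xi_h)=|\mathcal C|\log(2L+1).$$

Let $U_h$ consist of the observed part of $T_h$ at depths below $k$ (ports, erasures and observations), together with the $w_g$ at levels $0,\dots,k$. Let $V_h=U_{h^*}$ if the edge of $h$ is retained, and $V_h=*$ if it is erased. Put $y_h=(V_{h^*},V_h)$, so that $y_{h^*}$ is the reversal of $y_h$. We compute the entropies that appear in Lemma 5.

On the Markov half-tree, $U=U_o$ is a function of the data of the depth-$k$ experiment and of independent noise. Therefore
$$\tilde m:=\mathrm{Law}(x_o\mid U)=\mathbb E[m_o\mid U].$$
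As $U$ contains $w_o$, we have $|\tilde m-m_o|_\infty\le2\eta(L+1)$. Let $\tilde\zeta$ be the law of $\tilde m$, and define $\tilde Z,\tilde Z'$ using $\tilde\zeta$.

Across a retained edge, $(U_h,U_{h^*})$ has density $\tilde Z'$ with respect to two independent copies of $U$. Thus
$$H(Y)=H_2(\gamma)+(1-\gamma)\big(2H(U)-\mathbb E[\tilde Z'\log\tilde Z']\big).\tag{10}$$

At a vertex, $(a_v,(V_h)_{h\in v})$ has density $\tilde Z$ with respect to the law under which, given $a_v$, the $V_h$ are independent with law $\gamma\delta_*+(1-\gamma)\mathrm{Law}(U)$. This last law is also the true law of $V_h$ for a uniform half-edge. Hence
$$H(a_v,(V_h)_{h\in v})=H(a_v)+\bar\mu H_2(\gamma)+2\alpha H(U)-\mathbb E[\tilde Z\log\tilde Z].$$

The variable $U_h$ is determined by $w_h$, the port of $h$, $a_v$ and $(V_g)_{g\in v,\,g\ne h}$. Let $H_w$ be the conditional entropy of $w_h$ given the last three of these, for a uniform half-edge. A vertex has $2\alpha$ retained half-edges on average, so
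$$H(W)\le H(a_v)+\bar\mu H_2(\gamma)+2\alpha H(U)-\mathbb E[\tilde Z\log\tilde Z]+2\alpha H_w.\tag{11}$$

To place this labelling on $(G_N,s)$, approximate the finite-valued function $\lfloor\mathfrak m/\eta\rfloor$ in probability by a function of a bounded neighbourhood. Sample the observations, erasure marks and noises independently on $G_N$. Given $(G_N,s,a)$, the labels $y$ determine the erasure marks, and then the noises on all retained half-edges. Therefore
$$H(a,y\mid G_N)\ge N\Big[\frac{\bar\mu}2H_2(\gamma)+2\alpha\ell\Big]-o(N).$$

Apply Lemma 5, and then let the approximation error tend to zero. The alphabets stay fixed, so the limiting entropies converge to those in (10) and (11). The terms involving $H(U)$ and $H_2(\gamma)$ cancel, leaving
$$B(\theta,\tilde\zeta)\le\liminf_N\frac{\Delta(G_N)}N+H(a_v)-H(\mu)+2\alpha(H_w-\ell).\tag{12}$$

We have $H(a_v)-H(\mu)\le H_2(\theta)+\theta\log|\mathcal S|$. Also, $B(\theta,\tilde\zeta)\to B(\theta,\zeta)$ as $\eta\to0$. It remains to make $H_w-\ell$ small.

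### Step 3: stability controls the excess entropy

The variables conditioned on in $H_w$ determine the observed tree at depths below $k$ and the level-$k$ values $w_g$. Substitute $\eta w_g$ for $m_g$ in (5), and call the resulting root marginal $\hat m$.

Since $\psi>0$, the root marginal is a smooth function on a neighbourhood of the product of the message simplices. Its derivative in $m_g$ has norm at most $C|\mathrm{Cov}(x_o,x_{g^*})|$, with $C$ independent of $k$.

Now $\eta w_g=m_g+\eta\xi_g+O(\eta)$. The $\xi_g$ are centred and independent of one another and of the tree. Taylor's formula gives
$$\mathbb E|\hat m-m_o|\le\eta\big(CL\sqrt{\chi_k}+C_k\big)+O_{k,L}(\eta^2),$$
where $C_k$ does not depend on $L$. Consequently
$$w_o-\lfloor\hat m/\eta\rfloor=\xi_o+\epsilon,\qquad \limsup_{\eta\to0}\mathbb E|\epsilon|_1\le CL\sqrt{\chi_k}+C_k,$$
after adjusting the constants.

For $t>0$, the weights $e^{-t(|z|-L)_+/L}$ on $\mathbb Z$ sum to at most $2L+1+2L/t$. Apply Gibbs' inequality with these weights to each coordinate:
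$$H_w\le H(\xi_o+\epsilon)\le\ell+\frac{|\mathcal C|}t+\frac tL\,\mathbb E|\epsilon|_1.$$
In (12), let $\eta\to0$, then $L\to\infty$, then $k\to\infty$, and finally $t\to\infty$. This proves Proposition 9, and with it Theorem 7. ∎

## 7. Proof of Theorem 1

By uniform approximation we may assume that $\Phi$ is Lipschitz. Then, for some $\kappa$, both $|V|\Phi(\Lambda(G,\sigma))$ and $F=F_\Phi$ change by at most $\kappa$ when an edge is added within the degree bound.

By (F1) and (F2), it suffices to prove that $\mathbb EF(\mathbb G_n)/n$ converges for one choice of degree sequences with even sums. If $\bar\mu=0$, (F2) reduces the claim to edgeless graphs, where it follows from Stirling's formula. So assume $\bar\mu>0$, and let $N$ run along a subsequence attaining
$$f^+=\limsup_n\mathbb EF(\mathbb G_n)/n.$$

### Step 1: a local limit of Gibbs samples

Take $G$ uniform in $\mathcal M_N$, and choose $\sigma$ with probability $e^{N\Phi(\Lambda(G,\sigma))-F(G)}$. Let $\mathcal L_N$ be the empirical law of the rooted spin-labelled graph, with ports. By compactness, we may assume that $\mathcal L_N$ converges in law to a random measure $\mathcal L$. This measure is supported on trees. Let $P$ be the associated law of the two spin-labelled half-trees at an edge.

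We claim that, almost surely,
$$P\le e^{8\kappa}P_1\otimes P_1.\tag{13}$$
Choose independent uniform half-edges $h,g$. When $g\notin\{h,h^*\}$, replace $hh^*,gg^*$ by $hg,h^*g^*$ to obtain $\tilde G$. The map $(G,h,g)\mapsto(\tilde G,h,h^*)$ is an involution. It changes the probability of $(G,\sigma)$ by a factor of at most $e^{8\kappa}$, and it changes $\mathcal L_N$ by $o(1)$. With probability $1-o(1)$, it preserves the half-trees behind $h$ and $h^*$ to any fixed depth.

Thus, for cylinder sets $E,E'$ and continuous $u\ge0$,
$$\mathbb E[u(\mathcal L)P(E\times E')]\le e^{8\kappa}\,\mathbb E[u(\mathcal L)P_1(E)P_1(E')].$$
This proves (13).

Fix a tree law in the support of $\mathcal L$ that satisfies (13), and let $\phi$ be the value of $\Phi$ at its $r_0$-ball marginal. Condition $(G,\sigma)$ on $\mathcal L_N$ lying in a neighbourhood of this law. Let the neighbourhood shrink so slowly that the event has probability $e^{-o(N)}$.

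The conditioned pair converges locally. By concentration, it still satisfies $\mathbb EF(G)=Nf^++o(N)$. Taking the expectation of $-\log\mathbb P(G,\sigma)$ gives
$$H(G,\sigma)=\log|\mathcal M_N|+N(f^+-\phi)+o(N).\tag{14}$$

### Step 2: finite states

Fix $r\ge r_0$. Let $t_h$ be the spin-labelled half-tree behind $h$ in the universal cover, with ports, truncated at depth $r$. Define
$$x_h=(t_h,t_{h^*}),\qquad s_v=\big(\sigma_v,(t_{h^*})_{h\in v}\big).$$
The state $s_v$ determines the colours at $v$, and $G$ is proper for the involution that swaps the two coordinates. Let $p$ be the limiting state law. Lemma 5 and (14) give
$$f^+-\phi\le H(p)-H(\mu)-\frac{\bar\mu}2H(\pi).\tag{15}$$

In any proper matching of these states, the depth-$r$ half-tree behind $h$ is still $t_h$. This follows by induction on the depth. In particular, such a matching together with $\sigma$ determines $s$.

By (13), $P$ has a density $\rho$ with respect to $P_1\otimes P_1$. Let $\rho_r$ be its conditional expectation given the two depth-$r$ truncations. Under $\rho_r\cdot(P_1\otimes P_1)$, the colour $x_h$ has the same law as under $P$, and the two half-trees are conditionally independent given $x_h$.

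Each state-labelled half-tree is a function of its spin-labelled half-tree and its root colour. Also, a law within $\varepsilon$ of a product is within $3\varepsilon$ of the product of its own marginals. Applying this conditionally on $x_h$ shows that (1) holds with
$$\delta_r=3\,\|P-\rho_r\cdot(P_1\otimes P_1)\|.$$
By martingale convergence, $\delta_r\to0$ as $r\to\infty$.

### Step 3: a Markov limit with small relative entropy

Let $G'$ be given by Proposition 6. Since $(G',\sigma)$ determines $s$, (14) yields
$$H(G',\sigma)\ge\log|\mathcal M_N|+N(f^+-\phi)-o(N).$$
The limiting $r_0$-ball statistics are unchanged. The Gibbs variational inequality and the Lipschitz property give
$$H(\sigma\mid G')\le\mathbb EF(G')-N\phi+o(N)\le N(f^+-\phi+\kappa\bar\mu\delta_r)+o(N).$$
Subtracting, we obtain $\Delta(G')\le\kappa\bar\mu\delta_rN+o(N)$.

Fix a small $\gamma>0$. Cut each edge of $G'$ independently with probability $\gamma$, and rematch the freed half-edges uniformly, ignoring colours. This operation preserves the uniform law on $\mathcal M_N$, so it does not increase $\Delta$.

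In a local exploration, each cut edge now leads to an independent Markov half-tree. The new local limit is therefore $\mathbb T(p,\psi)$, where
$$\psi=(1-\gamma)\psi_0+\gamma>0.$$
Theorem 7, applied to $(p,\psi,\gamma)$, gives
$$\limsup_n\mathcal K_n/n\le\kappa\bar\mu\delta_r.\tag{16}$$

### Step 4: all sizes

Now let $(s,G)\sim\mathbb P_{n,\alpha n}$, and read the spins $\sigma$ from the states. Write $o_\gamma(1)$ for quantities that tend to zero with $\gamma$ at fixed $r$.

As $\gamma\to0$, we have $\alpha I_\psi\to\frac{\bar\mu}2H(\pi)$. Hence (4), (15) and $\mathcal K_n\ge0$ give
$$H(s\mid G)\ge n(f^+-\phi-o_\gamma(1))-o(n).$$

Call a half-edge *bad* if it is free or improperly matched. The expected fraction of bad half-edges is at most $2\gamma+o(1)$. By the same induction on depth as in Step 2, $s$ is determined by $G$, $\sigma$, and the locations and colours of the bad half-edges. Therefore $H(s\mid G,\sigma)\le o_\gamma(1)n+o(n)$.

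If the $r_0$-ball at $v$ is a tree without bad half-edges, it is the ball encoded by $s_v$. By Step 2 of Section 5, only $o(n)$ such balls contain cycles on average. So $\mathbb E\Phi(\Lambda(G,\sigma))\ge\phi-o_\gamma(1)-o(1)$, and
$$\mathbb EF(G)\ge H(\sigma\mid G)+n\,\mathbb E\Phi(\Lambda(G,\sigma))\ge n(f^+-o_\gamma(1))-o(n).$$

Complete $G$ to a maximal matching uniformly at random. This changes $\mathbb EF$ by $O(\gamma n)+o(n)$. By data processing, the completed graph has relative entropy at most $\mathcal K_n$ with respect to the configuration model, conditionally on its degrees. These degrees are i.i.d. with law $\mu$. Now (F1), (F2) and (16) give
$$\liminf_n\frac{\mathbb EF(\mathbb G_n)}n\ge f^+-o_\gamma(1)-C\sqrt{\delta_r},$$
where $C$ depends only on $D$ and $\kappa$. Let $\gamma\to0$ and then $r\to\infty$. ∎

## 8. Consequences and the counterexample

**Proof of Theorem 2.** For bounded degrees, Theorem 1 and local approximability show that $\mathbb Ef(\mathbb G_n)/n$ converges. By (F2), truncating the degrees at $D$ changes this quantity by at most $2\kappa\sum_k(k-D)_+\mu(k)+o(1)$. Letting $D\to\infty$ gives convergence of the expectations in general. Fact (F2) also shows that the limit depends only on $\mu$ and is $2\kappa$-Lipschitz. Almost sure convergence follows from (F1) and the Borel–Cantelli lemma. ∎

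**Proof of Corollary 3.** We use the elementary bound
$$0\le\frac{F_{\beta\Phi}(G)}{\beta n}-\max_\sigma\Phi(\Lambda(G,\sigma))\le\frac{\log|A|}\beta.\tag{17}$$

(a) The log-partition function is Lipschitz with constant $\max|\log J|$. On bounded-degree graphs it equals $F_\Phi$ for a linear $\Phi$ with $r_0=1$.

Minimum bisection is $1$-Lipschitz. When degrees are at most $D$, moving one vertex changes a cut by at most $D$. So minimum bisection is within $O(D)$ of
$$\min_{S\subseteq V}\Big(e(S,V\setminus S)+D\,\big||S|-n/2\big|\Big).$$
It is therefore locally approximable, by (17).

(b) Take $\Phi=-\|\cdot-\Lambda_0\|$. By (17) and Theorem 1, the distance from $\Lambda_0$ to $\{\Lambda(\mathbb G_n,\sigma)\}$ converges almost surely to a constant. Apply this to a countable dense set of $\Lambda_0$. Distance functions are $1$-Lipschitz on a compact simplex, so they converge uniformly. This is Hausdorff convergence.

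(c) With the same $\Phi$, let $g(\beta)=\lim F_{\beta\Phi}(\mathbb G_n)/n$ and $g_\infty=\inf_{\beta\in\mathbb N}g(\beta)$. We have
$$\mathcal N_n(\varepsilon)e^{-\beta\varepsilon n}\le e^{F_{\beta\Phi}(\mathbb G_n)}\le\mathcal N_n(\varepsilon)+|A|^ne^{-\beta\varepsilon n}.$$
The first inequality bounds the upper entropy by $g_\infty$. If $g_\infty>-\infty$, choose $\beta$ with $\log|A|-\beta\varepsilon<g_\infty$. The second inequality then bounds the lower entropy from below by $g_\infty$.

Finally, suppose $\bar\mu>0$, the degree sums are even and $\sum_id_n(i)^2=O(n)$. Then $\mathbb G_n$ is simple with probability bounded away from zero [18], and it is uniform conditionally on being simple. Exponential concentration transfers our conclusions to uniform simple graphs. As in [21], conditioning on the degrees also covers $G(n,c/n)$. ∎

**Proof of Theorem 4.** Let $u_k(G)$ be the least number of edges whose deletion leaves components of at most $k$ vertices. This parameter is additive, and adding an edge increases it by $0$ or $1$.

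Choose even integers $12\le a_1<b_1<a_2<b_2<\cdots$ growing so fast that each term $n$ after the first has the following property. With probability at least $0.9$, no subgraph of the cubic $\mathbb G_n$ whose order is at most the preceding term has more edges than vertices. This is possible because, for a fixed bound on the order, the expected number of such subgraphs is $O(1/n)$.

Put $g_j=u_{a_j}-u_{b_j}$ and
$$f(G)=\max_{V=V_1\sqcup V_2\sqcup\cdots}\ \sum_jg_j(G[V_j]),$$
where empty parts are allowed. Each $g_j$ is additive and $1$-Lipschitz, and an edge lies within at most one part. So $f$ is additive and $1$-Lipschitz. We now work on the event above.

If $n=b_j$, a spanning subgraph whose components have at most $a_j$ vertices has at most $n$ edges. Hence $f(G)\ge g_j(G)=u_{a_j}(G)\ge n/2$.

If $n=a_{j+1}$, the terms with $i>j$ vanish. For $i\le j$, first cut $G[V_i]$ optimally into components of at most $b_i$ vertices. Each of these contains at most one cycle. A component with $k>a_i$ vertices can then be cut into pieces of at most $a_i$ vertices by deleting at most $1+2k/a_i\le k/4$ edges. To do so, break its cycle, root the resulting subcubic tree at a leaf, and repeatedly detach a minimal descendant subtree with at least $a_i/2$ vertices. Thus $g_i(G[V_i])\le|V_i|/4$, and $f(G)\le n/4$.

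So $f(\mathbb G_n)/n$ is at least $1/2$ along one subsequence and at most $1/4$ along another, each with probability at least $0.9$. ∎
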